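\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[centering,vscale=0.7,hscale=0.7]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{definition-lemma}[equation]{Definition-Lemma}
\newtheorem{construction}[equation]{Construction}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
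\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fd}{\mathfrak d}
\newcommand{\hK}{\widehat K}
\newcommand{\os}{\bar s}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Log Calabi-Yau wall structures and intrinsic theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the Gross-Siebert construction. Every smooth polarized log Calabi-Yau pair with maximal boundary, and every polarized maximal Calabi-Yau degeneration, arises from a wall structure, and the theta functions defined by its broken lines depend only on the variety. The walls are extracted from the volume form, with no reference to a mirror. On a mirror family the construction returns the theta functions of Gross-Hacking-Siebert and Keel-White-Yu. These are therefore intrinsic: the bases defined by counting curves or disks can be read off from a single fibre, and every isomorphism of fibres permutes them up to scalars.
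\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements of main results}

A consistent wall structure on an integral affine manifold produces a (log) Calabi-Yau variety together with a basis of sections, the \emph{theta functions}, defined as sums over broken lines \cite{KS,GS11,GHK,GHS}. In mirror symmetry the walls come from counts of curves or disks on another variety \cite{GS22,KWY}. Thus theta functions belong to a variety together with a presentation. Two questions must be answered before they can be regarded as belonging to the variety itself, as in \cite[Conjecture 0.6]{GHK}. Does a given variety have such a presentation? If it has two, do they give the same theta functions? The route proposed in \cite{KWY} is to show that the variety occurs in its own double mirror family.

We answer both questions directly. Our starting point is that the charts of a wall structure preserve the volume form, and that this property determines them.

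\begin{assumption}\label{ass:setup}
Let $k$ be algebraically closed of characteristic zero. Let $O$ be the local ring of a smooth curve over $k$, or $k[[t]]$, with uniformizer $t$, fraction field $K$ and completion $\hK=k((t))$. Let $(X,D)$ be a geometrically integral projective log canonical (lc) pair over $K$ of dimension $n\ge1$, with $D$ reduced, and let $\Omega_X$ be a rational $n$-form with divisor $-D$. Let $L$ be an ample divisor; we allow $\bbQ$-Cartier $\bbQ$-divisors with fractional part supported on $D$. If $O=k[[t]]$ we assume that $D=0$ and $X$ is klt.

We freely make the \emph{base change} $K\subset K(t^{1/N})$. So we can scale $\Omega_X$ such that the log discrepancy defined by $\Omega_X\wedge\dlog t$ has minimum zero on the valuations of $K(X)$ extending $\ord_t$. Its zero set is the essential skeleton $\Sk$. The pair is \emph{maximal} if $\dim\Sk=n$.
\end{assumption}

There are two main cases.

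\begin{example}[Maximal degenerations]
$X$ is the generic fibre of a maximal degeneration of projective Calabi-Yau manifolds, and $D=0$.
\end{example}

\begin{example}[Log Calabi-Yau pairs with maximal boundary]\label{ex:constant}
$(X,D,L)$ is defined over $k$, and $K=k(t)$. Maximal then means that a dlt model has a zero stratum. If $L$ is effective with support $D$, we call $U=X\setminus D$ an \emph{affine log Calabi-Yau variety with maximal boundary}.
\end{example}

We work with the cone over $X$. Put
\[
R_K=\bigoplus_{d\ge0}H^0(X,dL)\,T^d\subset K(X)[T],\qquad \Omega=\Omega_X\wedge\dlog T .
\]
The divisor of $\Omega$ on $\Spec R_K$ is minus the reduced cone over $D$.

\begin{definition}\label{def:model}
An \emph{integral valuation} is one of the form $\sum f_dT^d\mapsto\min_d(v(f_d)+cd)$, where $v\in\Sk$ is $\bbZ$-valued and $c\in\bbZ$. A \emph{model} is a graded $O$-algebra
\[
R(\cV)=\{f\in R_K\mid v(f)\ge0\text{ for all }v\in\cV\},
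\]
for $\cV$ a nonempty finite set of integral valuations. Its central fibre is slc by Proposition \ref{prop:rees}. The model is \emph{broken toric} if each irreducible component of the central fibre is a possibly non-normal affine toric variety, graded by a one parameter subgroup, on which $\Omega$ is an invariant form.
\end{definition}

The central fibre of a broken toric model has a basis of monomials, indexed by a set $B(\bbZ)$ of integer points in a cone complex $B$. Here is our definition of theta functions. The details are in Sections \ref{sec:monomials} and \ref{sec:theta}.

\begin{construction}\label{const:intro}
For each $q\in B(\bbZ)$, lift the monomial with exponent $q$ to a function $z^q$ on the formal neighborhood of its non-vanishing locus. We ask that, to any finite order in $t$, $B$ is divided into chambers on each of which
\begin{enumerate}
\item $q\mapsto z^q$ is multiplicative, and
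\item $\Omega=\dlog z^{e_0}\wedge\dots\wedge\dlog z^{e_n}$, for $e_0,\dots,e_n$ a basis of the lattice,
\end{enumerate}
in both cases up to constant factors. Such lifts exist and are unique up to scalars. The \emph{theta functions} $\theta_q$ are the basis dual to the functionals $f\mapsto\Res(f\,\Omega/z^q)$.
\end{construction}

\begin{theorem}\label{thm:main}
Let $(X,D,L)$ be as in Assumption \ref{ass:setup}.
\begin{enumerate}
\item Suppose the pair is maximal, $X\setminus D$ is klt, and $D$ is the support of an effective Cartier divisor. Then after base change there is a broken toric model.
\item Every broken toric model carries a canonical wall structure. Outside codimension two its formal completion is glued from the Gross-Siebert charts of this structure. The sums $\theta_q$ over broken lines form a basis of $R_K\otimes\hK$.
\item Up to scaling its elements, this basis is the same for all broken toric models.
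\item It is valuatively independent: $v(\sum a_q\theta_q)=\min v(a_q\theta_q)$ in each degree, for all $a_q\in\hK$ and $v\in\Sk$.
\end{enumerate}
\end{theorem}

The precise form of (2) is Theorem \ref{thm:monomials} together with Propositions \ref{prop:walls} and \ref{prop:broken}. It makes no assumption of local rigidity or simplicity, and none on a log structure.

\begin{theorem}\label{thm:affine}
In Example \ref{ex:constant}, suppose there is a broken toric model. Then the theta functions are defined over $k$. In the affine case they form a basis of $\cO(U)$ which, up to scaling, depends only on the abstract variety $U$. This applies to every klt affine log Calabi-Yau variety with maximal boundary.
\end{theorem}

The next result shows that these are the theta functions of mirror symmetry.

\begin{theorem}\label{thm:mirror}
\leavevmode
\begin{enumerate}
\item Consider a projective family over $k[[t]]$ constructed as in \cite{GHS} from consistent wall structures on a compact polyhedral affine manifold without boundary. Suppose the generic fibre $X$ is klt with $K_X\sim0$. Then the theta functions of \cite{GHS} are those of Theorem \ref{thm:main}.
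\item Let $(Y,D_Y)$ be an almost minimal snc compactification of a smooth affine log Calabi-Yau variety with maximal boundary, in the sense of \cite{KWY}, such that $D_Y$ is the support of an effective ample divisor. Let $V$ be any fibre of the mirror family over the structure torus. Then the basis of $\cO(V)$ constructed in \cite{KWY} is that of Theorem \ref{thm:affine}.
\end{enumerate}
In particular every isomorphism between two varieties as in \textup{(1)} that preserves the polarizations, and every isomorphism between two varieties as in \textup{(2)}, takes theta functions to multiples of theta functions.
\end{theorem}

So the multiplication table of $\cO(V)$, defined by counting analytic disks in $Y$, is determined up to rescaling the basis by $V$ alone. Combining Theorems \ref{thm:main}(4) and \ref{thm:mirror}(1) also shows that the Gross-Siebert theta functions of a degeneration of compact Calabi-Yau manifolds are valuatively independent, which answers a question of Y.~Li \cite{Li25,Li26}.

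\begin{remark}
We do not prove the double mirror conjecture, nor the conjectures of \cite{KWY} on toric covers of moduli spaces. For a variety that is not given as a mirror we make no claim that the wall functions count curves.
\end{remark}

We sketch the argument. At each order in $t$, condition (2) of Construction \ref{const:intro} asks for piecewise linear functions $h_m$ on each cone of $B$, one for each monomial $z^m$ of degree zero, with prescribed derivative in the direction $m$. Regularity of $z^q$ forces $h_m$ to vanish where $m$ points out of the cone. This transport equation has exactly one solution, and the residue theorem on a nodal curve shows that the solutions on adjacent cones agree. To compare two models we join them by a family over $xy=t$. The change of model is then recorded by a convex function on each cone, and convexity is exactly what keeps the solution of the transport equation free of poles.

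\medskip\noindent\textbf{Related works.}
Theta functions on a given variety were constructed for surfaces in \cite{GHK,LZ} and for cluster varieties in \cite{GHKK}. Valuative independence in those settings is due to \cite{Man,CMMM}. Blum and Liu \cite{BL} proved that valuatively independent bases exist in general, and showed that they are not unique. Section \ref{sec:models} follows their use of multigraded Rees algebras, which extends the two parameter families of \cite{ABB}. The property of theta functions that we turn into a definition is the one used in \cite{GHK,GHS} to compute structure constants. Mandel \cite{Man} expressed theta coefficients on surfaces as integrals. Our central fibres are a variant of Alexeev's stable toric varieties \cite{Ale}.

\section{Models}\label{sec:models}

We use standard facts about slc pairs from \cite{Kol13,Kol23}; over $k[[t]]$ they rest on the vanishing theorems of \cite{Mur}. \emph{Demi-normal} means $S_2$ and nodal in codimension one.

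\begin{construction}\label{const:rees}
Let $\cV_0,\dots,\cV_r$ be nonempty finite sets of integral valuations. Let
\[
S=\Spec O[x_0,\dots,x_r]/(x_0\cdots x_r-t),
\]
a regular scheme, and let $S^\circ$ be the locus $t\neq0$. For $v\in\cV_i$ let $\tilde v$ be its Gauss extension with $\tilde v(x_j)=0$ for $j\ne i$, so that $\tilde v(x_i)=1$. Let $\cR\subset R_K\otimes_K\cO(S^\circ)$ be the subring on which all the $\tilde v$ are non-negative. The torus $\bbT=\bbG_m^{r+1}$ acts, by the grading and by the rescalings of the $x_i$ that fix $t$. The semi-invariants are the elements $fx^{-a}$, with $f\in R_K$ homogeneous, $a\in\bbZ^{r+1}$, and $v(f)\ge a_i$ for all $i$ and $v\in\cV_i$. For $r=0$ we have $\cR=R(\cV_0)$. Let $\cD\subset\Spec\cR$ be the closure of the cone over $D$.
\end{construction}

\begin{proposition}\label{prop:rees}
The algebra $\cR$ is finitely generated and flat over $S$. Its quotient by any subset of the $x_i$ is demi-normal. The central fibre $x_0=\dots=x_r=0$ of $(\Spec\cR,\cD)$ is slc, and $\Omega$ generates the relative log canonical sheaf.
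\end{proposition}

\begin{proof}
Write $\dlog x=\dlog x_0\wedge\dots\wedge\dlog x_r$. By our scaling, $\Omega_X$ is a regular relative log form on an snc model of $X$. As $S\to\Spec O$ is log smooth, $\Omega_X\wedge\dlog x$ and $\Omega\wedge\dlog x$ have non-negative log discrepancy at every divisor centered over $S$.

Choose a regular $\cZ$, projective over $S$, which resolves $X\times S^\circ$, on which each $\tilde v$ is a divisor, and on which $t=0$ together with the divisor of $\Omega_X$ has snc support. Call a divisor vertical if it lies in $t=0$. View $\Omega_X$ as a rational section of $\omega_{\cZ/S}$ and write its divisor as $N-\Delta$, with $N,\Delta$ effective without common component. By the first paragraph $\Delta$ is reduced and has no vertical component, so none of its strata lies in $t=0$. Each component of $N$ is either exceptional over $X\times S^\circ$, or vertical and different from the $\tilde v$.

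Izumi's inequality \cite[\S6]{BFJ} says that two divisorial valuations of $K(X)$ extending $\ord_t$ differ by $O(d)$ on $H^0(X,dL)$. So for any vertical divisor $w$ and any $fx^{-a}\in\cR$ of degree $d$ we have $w(f)\ge w(t)\max a_i-O(d)$, and hence $w(fx^{-a})\ge-O(d)$. It follows that $\cR$ is the section ring of a $\bbQ$-divisor $H$ on $\cZ$ extending the pullback of $L$, and that the ring is unchanged if we add to $H$ a positive multiple of $N$.

Replace $H$ by an effective $\bbQ$-linearly equivalent divisor containing no stratum of $\Delta$. For small $\epsilon>0$ the pair $(\cZ,\Delta+\epsilon H)$ is dlt, with log canonical class $N+\epsilon H$. Over $S^\circ$ it has a good minimal model, because $L$ is ample \cite[Lemma 2.10]{HX}. By \cite[Theorem 1.1]{HX}, a dlt pair projective over a base has a good minimal model if it has one over an open set meeting the image of each lc center. Thus $\cR$ is finitely generated. When $O=k[[t]]$ we have $\Delta=0$, and we use instead finite generation for klt pairs with big boundary over an excellent base \cite{LM}.

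By its definition $\cR$ is normal, and its prime divisors in $t=0$ are among the $\tilde v$. So each $x_i=0$ is reduced, and $\Omega\wedge\dlog x$ has divisor $-\cD-\sum(x_i=0)$. By the first paragraph $(\Spec\cR,\cD+\sum(x_i=0))$ is lc. A pair over a regular base that is lc after adding the pullback of a full system of coordinate divisors is a flat family of slc pairs \cite[Theorem 4.54]{Kol23}; see also \cite[\S2.1]{BL}. This gives the remaining statements.
\end{proof}

\begin{remark}\label{rem:recognition}
Conversely, let $R$ be a flat finitely generated graded $O$-algebra with generic fibre $R_K$. Suppose the central fibre is reduced and $\Omega$ generates $\omega_{R/O}$ at its generic points. Then $R$ is normal and the components define integral valuations, so $R$ is a model. In particular a base change of a model is a model, with the same central fibre. So is the pullback of $\cR$ along $x_0=\dots=x_r=t^{1/(r+1)}$.
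\end{remark}

\section{Existence of broken toric models}\label{sec:existence}

Here we prove Theorem \ref{thm:main}(1). We apply Construction \ref{const:rees} to about $N^n$ valuations. A component of the central fibre on which the generic $\bbT$-orbit has dimension $\rho+1$ can distinguish only about $N^\rho$ of them, and this forces $\rho=n$.

Fix an snc model of $(X,D)$. By maximality it has a closed point $p$, with parameters $y_0,\dots,y_n$, whose monomial valuations form an $n$-dimensional face of $\Sk$. Let $\Sigma$ be a compact rational $n$-simplex in the interior of this face. We extend the valuations $v\in\Sigma$ to all base changes by choosing the roots of $t$ among Puiseux series in the $y_i$. We extend them to $R_K$ by $v(T)=v(h)$, where $0\neq h\in\cO_p$ is chosen so that $T\mapsto h$ sends $R_K$ into $\cO_p[1/t]$. Then $v\mapsto v(f)$ is concave on $\Sigma$ for every homogeneous $f$, over any base change.

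After a first base change, some interior point $v_*$ of $\Sigma$ is integral. From now on valuations are scaled so that $v(t)=1$, and $C$ denotes constants independent of any further base change $K_N=K(t^{1/N})$. The model defined by $v_*$ over $K_N$ is the base change of the finitely generated algebra $R(\{v_*\})$. Hence for $f$ homogeneous over $K_N$,
\begin{equation}\label{eq:bound}
v_*(f)=0\quad\Longrightarrow\quad |v(f)|\le C\deg f\quad\text{for all }v\in\Sigma .
\end{equation}
The lower bound comes from writing $f$ in the generators, and the upper bound then follows from concavity.

Let $F$ be an effective Cartier divisor with support $D$. For a suitable $d$ choose nonzero $s_0,\dots,s_l\in H^0(X\setminus D,dL)\,T^d$ such that
\begin{enumerate}[label=(\alph*)]
\item they include a power of each member of a set of homogeneous generators of $R(\{v_*\})$;
\item they include generators of the line bundle $\cO(dL+F)$;
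\item the map $u\mapsto(u(s_j/s_0))_j$ has finite fibres on $\Sk$.
\end{enumerate}
For (c) it is enough that the ratios include local parameters at the generic point of each stratum of the snc model.

For divisible $N$, let $v_0,\dots,v_r$ be the points of $\Sigma$ that are integral over $K_N$. Then
\begin{equation}\label{eq:many}
r+1\ge N^n/C .
\end{equation}
Form $\cR$ over $K_N$ with $\cV_i=\{v_i\}$.

\begin{proposition}\label{prop:dense}
For large divisible $N$, $\bbT$ has a dense orbit on every component $Z$ of the central fibre of $\cR$.
\end{proposition}

\begin{proof}
Let $\eta$ be the generic point of $Z$. By Proposition \ref{prop:rees} it lies outside $\cD$, and $x_0,\dots,x_r$ are regular parameters at $\eta$. For $\lambda$ in the standard $r$-simplex let $u_\lambda$ be the monomial valuation at $\eta$ with $u_\lambda(x_i)=\lambda_i/N$. It is $\bbT$-invariant and has log discrepancy zero, so its restriction to $K(X)$ lies in $\Sk$. As the divisor $x_i=0$ is irreducible, the $i$-th vertex gives $\tilde v_i$.

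Let $\Lambda\subset\bbZ\times\bbZ^{r+1}$ be generated by the pairs $(\deg f,a)$ for which $fx^{-a}\in\cR$ is a unit at $\eta$, and let $M\subset\bbZ^{r+1}$ be its degree zero part. It contains $(1,\dots,1)$. If $\operatorname{rk}M=\rho+1$, the generic $\bbT$-orbit in $Z$ has dimension $\rho+1$. Let $P$ be the image of the simplex in $\operatorname{Hom}(M,\bbR)$, so $\dim P\le\rho$.

A nonzero homogeneous section $s$ over $X\setminus D$ lies in $\cO_\eta[1/t]$. Therefore
\begin{equation}\label{eq:newton}
u_\lambda(s)=\tfrac1N\min_a\langle\lambda,a\rangle ,
\end{equation}
where $a$ runs over the vertices of its Newton polyhedron. The leading coefficient at a vertex is a semi-invariant rational function on $Z$, so $(\deg s,a)\in\Lambda$. Thus the restriction of $u_\lambda$ to $K_N(X)$ depends only on the image of $\lambda$ in $P$. It also determines this image, since $u_\lambda(f)=\langle\lambda,a\rangle/N$ when $fx^{-a}$ is a unit at $\eta$. In particular the $v_i$ give $r+1$ distinct points of $P$, at which the elements of $M$ take integer values.

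Next we claim
\begin{equation}\label{eq:sbound}
|u_\lambda(s_j)|\le C\qquad\text{for all }j,\lambda .
\end{equation}
The lower bound holds at the vertices, hence everywhere by concavity. Choose a unit $fx^{-a}$ at $\eta$ with $\deg f>0$, and scale $f$ by a power of $t^{1/N}$ so that $v_*(f)=0$. Then $u_\lambda(f)$ is linear in $\lambda$, so $|u_\lambda(f)|\le C\deg f$ by \eqref{eq:bound}. Since $f$ is a polynomial with integral coefficients in the generators of $R(\{v_*\})$, the minimum of $u_\lambda$ over the sections in (a) is at most $C$. The minimum over the sections in (b) is then at most $C-u_\lambda(F)$, where $F$ is pulled back and extended to the snc model. By the lower bound, $u_\lambda(F)\le C$. As $X\setminus D$ is klt, this inequality defines a compact subset of $\Sk$. All $u(s_i/s_j)$ are bounded there, and \eqref{eq:sbound} follows.

Put $g_j(\lambda)=u_\lambda(s_j)-d\,u_\lambda(f)/\deg f$. By \eqref{eq:newton} and \eqref{eq:sbound} these descend to concave piecewise affine functions on $P$ with $|g_j|\le C$, and $N(g_j-g_0)$ has slopes in $M$. Put the centroid of $P$ at the origin, so that $-P\subset nP$, and take a general point $b\in\frac12P$. For $b'\in P$ the point $b-(b'-b)/(2n+1)$ also lies in $P$. Applying concavity at both points gives
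\[
|d_bg_j(b'-b)|\le C\qquad\text{for all }b'\in P .
\]
By (c), the map $(g_j-g_0)_j$ has finite fibres on $P$. So we can choose $\dim P$ of the slopes $N\,d_b(g_j-g_0)\in M$ that separate the points of $P$. Each takes at most $CN$ values on the $v_i$. Hence $r+1\le(CN)^{\rho}$, and by \eqref{eq:many} we have $\rho=n$ for large $N$.
\end{proof}

The form $\Omega$ is $\bbT$-invariant. So the pullback of $\cR$ in Remark \ref{rem:recognition} is a broken toric model, and Theorem \ref{thm:main}(1) is proved.

\section{Volume preserving monomials}\label{sec:monomials}

\subsection{The central fibre}

Let $\kappa$ be a field of characteristic zero and $R_0$ a finitely generated positively graded $\kappa$-algebra. Suppose $Y_0=\Spec R_0$ is demi-normal of dimension $n+1$, $D_0$ is a reduced divisor, and $\Omega$ generates $\omega_{Y_0}(D_0)$. We assume $Y_0$ is broken toric as in Definition \ref{def:model}. So each component is $\Spec\kappa[\Gamma_\sigma]$, for a monoid $\Gamma_\sigma$ that generates a lattice $\Lambda_\sigma$ and a cone $\sigma$, and the degree is a linear function, positive on $\sigma\setminus0$.

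The normalization of the component is $\Spec\kappa[\sigma\cap\Lambda_\sigma]$. Its toric boundary is the polar locus of $\Omega$, so each facet $\rho\subset\sigma$ corresponds to a component either of $D_0$ or of the conductor. We call $\rho$ \emph{outer} or \emph{inner} accordingly. The gluing involution on the normalized conductor changes the sign of the residue of $\Omega$ \cite[5.8]{Kol13}. It therefore preserves the open orbits, and takes monomials to multiples of monomials. So it identifies inner facets by lattice isomorphisms. A function on the normalization descends to $Y_0$ exactly when it is compatible with the involution, and the same holds over any open set. Let $B$ be the quotient of $\coprod\sigma$ by these identifications.

\begin{definition-lemma}\label{lem:B}
Each $\sigma$ embeds in $B$, and each inner facet is glued to a facet of a different cone. Let $B(\bbZ)\subset B$ be the union of the $\Gamma_\sigma$. Then $R_0$ has a basis $(\os_q)_{q\in B(\bbZ)}$, where $\os_q$ is a nonzero multiple of the monomial with exponent $q$ on each component whose cone contains $q$, and is zero on the others. The open set $Y_{0,q}=\{\os_q\ne0\}$ is connected. For $p,q\in\Gamma_\sigma$, the function $\os_p\os_q/\os_{p+q}$ is a nonzero constant on $Y_{0,p+q}$.
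\end{definition-lemma}

\begin{proof}
The compatibility conditions say that the coefficients at glued exponents agree up to fixed nonzero factors. So if a function on $Y_0$ has a nonzero coefficient at one point of an equivalence class, it has one at every point. Any rational point of $\sigma$ has a multiple $q\in\Gamma_\sigma$, and some function on $Y_0$ restricts to exactly that monomial. Hence $q$ is equivalent to no other point of $\sigma$. A facet could then be glued to itself only by a translation, which would preserve the residue of $\Omega$, a contradiction.

Finally, the conditions do not mix different classes. A class of lattice points supports a line of functions if the product of the factors around each loop is $1$, and supports no function otherwise. The remaining statements follow, since the identifications are linear on faces.
\end{proof}

Let $(A,\fm)$ be a complete noetherian local $\kappa$-algebra with residue field $\kappa$, and $R$ a flat finitely generated graded $A$-algebra with $R/\fm R=R_0$. We suppose that $\Omega$ is extended to a degree zero generator of the relative log canonical sheaf, for a deformation $\cD$ of $D_0$. Let $Y_q$ be the open formal subscheme of the $\fm$-adic completion of $\Spec R$ supported on $Y_{0,q}$. We write $Y_\sigma$ or $Y_\rho$ for $Y_q$ when $q$ is interior to a maximal cone $\sigma$ or to a facet $\rho$. Modulo $\fm$ their rings of functions are
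\[
\kappa[\Lambda_\sigma],\qquad \kappa[\Lambda_\rho][u,u']/(uu')\ \ (\rho\text{ inner}),\qquad\kappa[\Lambda_\rho][u]\ \ (\rho\text{ outer}).
\]
All computations below take place modulo a power of $\fm$.

\subsection{Residues}

\begin{lemma}\label{lem:residue}
Let $E$ be a $\bbQ$-algebra, $I\subset E$ a nilpotent ideal, and $G$ a flat $E$-algebra.
\begin{enumerate}
\item Suppose $G/I=(E/I)[w^{\pm1}]$. Any lift of $w$ gives $G=E[w^{\pm1}]$. The \emph{residue} of a relative one form, that is, its coefficient at $\dlog w$, is independent of the lift. The same holds for top forms in several variables.
\item Suppose $G/I=(E/I)[u,u']/(uu')$. There are lifts with $G=E[u,u']/(uu'-f)$, $f\in I$. A section of $\omega_{G/E}$ has opposite residues on $u\ne0$ and on $u'\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), forms modulo exact forms are freely generated by $\dlog w$, and a change of lift alters $\dlog w$ by the exact form $d\log(1+\epsilon)$, with $\epsilon$ nilpotent. For (2), any lifts satisfy a single relation $uu'=f+ua+u'b$ with $f\in I$ and $a,b\in IG$. Replacing $u,u'$ by $u-b,u'-a$ and iterating removes $a$ and $b$. Now $\omega_{G/E}$ is generated by $\dlog u=-\dlog u'$, and $G$ has the basis $1,u^i,u'^i$, $i\geq 1$. Only the coefficient of $1$ contributes to either residue.
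\end{proof}

By (1), top forms on $Y_\sigma$ have a residue $\Res_\sigma$ in $A$, defined up to an overall sign, and $\Res_\sigma\Omega$ is a unit. Let $\rho$ be an inner facet between $\sigma$ and $\sigma'$. Lifting the monomials in $\Lambda_\rho$ makes $Y_\rho$ a flat family of nodal curves over a torus. So by (2),
\begin{equation}\label{eq:res}
\Res_\sigma(f\Omega)/\Res_\sigma\Omega=\Res_{\sigma'}(f\Omega)/\Res_{\sigma'}\Omega\qquad\text{for }f\in\cO(Y_\rho).
\end{equation}

\subsection{Monomial systems}

\begin{definition}\label{def:system}
A \emph{monomial system} is a family of homogeneous units $z^q\in\cO(Y_q)$, $q\in B(\bbZ)$, lifting nonzero multiples of the $\os_q$, with the following property. For each $j$, every $\sigma$ has a subdivision into finitely many closed rational cones, the \emph{chambers}, such that modulo $\fm^j$:
\begin{enumerate}
\item If $p,q$ lie in one chamber, then $z^pz^q/z^{p+q}$ is a constant on $Y_{p+q}$.
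\item Let $\fu\subset\sigma$ be a chamber. By (1) there is a homomorphism $e\mapsto z_\fu^e$ from $\Lambda_\sigma$ to $\cO(Y_\sigma)^\times$ which agrees with $z^q$ up to constants for $q\in\fu$; we call it a \emph{chart}. Then $\Omega$ is a constant multiple of
\[
\Omega_\fu=\dlog z_\fu^{e_0}\wedge\dots\wedge\dlog z_\fu^{e_n},
\]
for $e_0,\dots,e_n$ a basis of $\Lambda_\sigma$.
\end{enumerate}
Constants are elements of $A^\times$. We can always refine the chambers to a simplicial subdivision of the complex $B$.
\end{definition}

\begin{theorem}\label{thm:monomials}
A monomial system exists, and it is unique up to multiplying each $z^q$ by a constant.
\end{theorem}

\begin{proof}
We first compute the effect of a small change. Let $J=\fm^j/\fm^{j+1}$, $j\ge1$, and work modulo $\fm^{j+1}$. Replace $z^q$ by $z^q(1+h(q))$, where $h(q)\in J\otimes\cO(Y_{0,q})$ has degree zero. On the component $\sigma$ write
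\[
h(q)=\sum_m h_m(q)\,z^m,\qquad m\in\Lambda_\sigma,\quad\deg m=0 .
\]
Suppose the $h_m$, $m\ne0$, are linear on a chamber $\fu$. Then $\dlog z_\fu^e$ changes by $\sum h_m(e)z^m\dlog z^m$, so
\begin{equation}\label{eq:change}
\Omega_\fu\quad\text{is multiplied by}\quad1+\sum_{m\ne0}(\partial_mh_m)\,z^m ,
\end{equation}
where $\partial_m$ is the derivative in the direction $m$. Since $\deg m=0$, the ray $q+\bbR_{\ge0}m$ leaves $\sigma$ at a finite time $\lambda_m(q)$. This is a continuous piecewise linear function of $q$. The monomial $z^m$ is regular on the normalization of $Y_{0,q}$ exactly when $\lambda_m(q)>0$.

\smallskip\noindent\emph{Uniqueness.}
Suppose two systems agree modulo $\fm^j$. Modulo $\fm^{j+1}$ they differ by some $h$ as above. By condition (1), each $h_m$ with $m\ne0$ extends to a continuous piecewise linear function on $\sigma$. By (2) and \eqref{eq:change}, it is constant along the lines in the direction $m$. By regularity it vanishes where these lines leave $\sigma$. So $h_m=0$. Thus $h(q)$ is constant on each component of the connected scheme $Y_{0,q}$, and after rescaling the systems agree modulo $\fm^{j+1}$.

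\smallskip\noindent\emph{Existence.}
The $\os_q$ satisfy both conditions modulo $\fm$. Suppose we have a system modulo $\fm^j$, with a simplicial subdivision of $B$. We extend it in three steps.

\smallskip\noindent\emph{Step 1: a lift satisfying \textup{(1)}.}
Choose a point $v\in B(\bbZ)$ on each ray, and any lift of $z^v$. For general $q$ write $Nq=\sum a_vv$, with positive integers $N,a_v$, in the smallest cone containing $q$. Modulo $\fm^j$ we have $(z^q)^N=c\prod(z^v)^{a_v}$ on $Y_q$. Lift the constant $c$. There is a unique lift of $z^q$ for which the equation still holds. For $p,q$ in one chamber, $z^pz^q/z^{p+q}$ is constant modulo $\fm^j$ and has a constant power, so it is constant.

\smallskip\noindent\emph{Step 2: the error.}
For each chamber write
\[
\Omega=c_\fu\Big(1+\sum_{m\ne0}g_{\fu,m}z^m\Big)\Omega_\fu,\qquad c_\fu\in A^\times,\quad g_{\fu,m}\in J,\quad \deg m=0 .
\]
Let $\fu,\fu'$ meet along a codimension one cone $\fd$, with lattice $\Lambda_\fd$. It lies either inside some $\sigma$ or in an inner facet $\rho$. We claim that
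\begin{equation}\label{eq:match}
g_{\fu,m}z^m=g_{\fu',m}z^m\qquad\text{for }m\in\Lambda_\fd ,
\end{equation}
where in the second case both sides are restricted to the double locus. Indeed, the two charts agree on $\Lambda_\fd$ up to constants. These common monomials make $Y_\sigma$, or $Y_\rho$, a family of curves as in Lemma \ref{lem:residue} over $E=(A/\fm^{j+1})[\Lambda_\fd]$. The relative residue of $\Omega$, computed in the chart $\fu$, is $c_\fu(1+\sum_{m\in\Lambda_\fd\setminus0}g_{\fu,m}z^m)$ times the invariant form of the base. By the lemma the chart $\fu'$ gives the same element up to sign. Comparing constant terms, and then the others, gives \eqref{eq:match}.

\smallskip\noindent\emph{Step 3: the correction.}
Let $g_m$ be the function on $\sigma$ with value $g_{\fu,m}$ on the interior of $\fu$. For general $q\in\sigma$ put
\begin{equation}\label{eq:transport}
h_m(q)=-\int_0^{\lambda_m(q)}g_m(q+\lambda m)\,d\lambda .
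\end{equation}
This is a finite sum of the $g_{\fu,m}$ with coefficients that are rational piecewise linear functions of $q$, and $\partial_mh_m=g_m$. It can jump only when a segment of the ray crosses a cone $\fd$ parallel to $m$, and by \eqref{eq:match} it does not. So $h_m$ extends to a continuous piecewise linear function on all of $\sigma$.

We check that $h(q)=\sum_{m\ne0}h_m(q)z^m$ defines a function on $Y_{0,q}$. If $\lambda_m(q)=0$ then $h_m(q)=0$, so $h(q)$ is regular on the normalization. Let $\rho\ni q$ be an inner facet. Only the terms with $m\in\Lambda_\rho$ survive on the corresponding divisor. For these the ray in \eqref{eq:transport} stays in $\rho$. For general $q\in\rho$ the integrands on the two sides agree by \eqref{eq:match}. So the two restrictions agree, for all $q\in\rho$ by continuity, and $h(q)$ descends.

Refine the subdivision of $B$ so that all $h_m$ are linear on chambers. The functions $z^q(1+h(q))$ satisfy (1), and by \eqref{eq:change} they satisfy (2). This completes the induction.
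\end{proof}

\section{Theta functions and broken lines}\label{sec:theta}

We keep the notation of Section \ref{sec:monomials} and fix a monomial system.

\begin{definition-lemma}\label{def:theta}
For $q\in B(\bbZ)$ and $f\in R$ of the same degree, put
\[
c_q(f)=\Res_\sigma(f\Omega/z^q)/\Res_\sigma\Omega\in A,\qquad\sigma\ni q .
\]
This is independent of $\sigma$. Modulo $\fm^j$ it is the coefficient of $z^q$ in the expansion of $f$ in the chart of any chamber containing $q$. In each degree the $c_q$ form a basis of the dual of $R$. The \emph{theta functions} $\theta_q\in R$ are the dual basis.
\end{definition-lemma}

\begin{proof}
The cones containing $q$ are connected through inner facets containing $q$, so \eqref{eq:res} gives independence. The second statement is Definition \ref{def:system}(2). Modulo $\fm$ the $c_q$ are dual to multiples of the $\os_q$.
\end{proof}

By Theorem \ref{thm:monomials}, the $\theta_q$ are well defined up to constants, and commute with base change along local homomorphisms $A\to A'$.

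Now fix $j$, a subdivision of $B$, and a chart for each chamber. A \emph{wall} is a codimension one cone $\fd$ of the subdivision. Let $E_\fd=(A/\fm^j)[\Lambda_\fd]$ be the ring generated by its monomials. The charts are glued by the formulas of \cite[\S2]{GHS}, with constant factors as gluing data.

\begin{proposition}\label{prop:walls}
The following hold modulo $\fm^j$.
\begin{enumerate}
\item Let $\fd$ separate $\fu,\fu'\subset\sigma$, with primitive normal $\nu$ positive on $\fu'$. There are $f_\fd\in1+\fm E_\fd$ and constants $c(e)$ such that
\[
z_{\fu'}^e=c(e)\,z_\fu^e\,f_\fd^{\langle\nu,e\rangle}.
\]
\item Let $\fd$ lie in an inner facet $\rho$ and separate $\fu,\fu'$. Let $u=z_\fu^e$ and $u'=z_{\fu'}^{e'}$, where $e,e'$ point into the respective cones and generate their lattices modulo $\Lambda_\rho$. Then
\[
\cO(Y_\rho)=E_\fd[u,u']/(uu'-f_\fd),\qquad f_\fd\in\fm E_\fd .
\]
\item If $\fd$ lies in an outer facet $\rho$, then $\cO(Y_\rho)=E_\fd[u]$, with $u$ as in \textup{(2)}.
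\end{enumerate}
\end{proposition}

\begin{proof}
Dividing $\Omega$ by the invariant form of $\Spec E_\fd$, and by a constant, gives a relative one form $\alpha$ with residue $1$. It equals $\dlog z_\fu^e$, for $e$ a suitable generator modulo $\Lambda_\fd$. Two relative coordinates with the same $\dlog$ differ by a unit of $E_\fd$. This gives (1).

For (2), start with coordinates $u,u'$ as in Lemma \ref{lem:residue}(2). Then $\alpha=(1+\sum b_iu^i+\sum b_i'u'^i)\dlog u$, with $b_i,b'_i\in\fm E_\fd$. Multiply $u$ by $\exp(\sum b_iu^i/i-\sum b'_iu'^i/i)$, and $u'$ by the inverse. Now $\alpha=\dlog u=-\dlog u'$. So $u,u'$ differ from $z_\fu^e,z_{\fu'}^{e'}$ by units of $E_\fd$. The proof of (3) is the same, starting with an equation $u$ for $\cD$.
\end{proof}

Broken lines are defined as usual. A \emph{broken line for $p\in B(\bbZ)$} comes in from infinity in a chamber containing $p$, carrying the monomial $z^p$. While it carries $az_\fu^m$ it travels in the direction $-m$. When it crosses a wall, we rewrite the monomial in the next chart using Proposition \ref{prop:walls}, where only positive powers of $f_\fd$ occur, and keep one term.

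\begin{proposition}\label{prop:broken}
Let $b$ be a general point of a chamber $\fu$. Modulo $\fm^j$, the expansion of $\theta_p$ in the chart $\fu$ is the sum of the final monomials of the broken lines for $p$ ending at $b$.
\end{proposition}

\begin{proof}
To compute the term with exponent $m$, follow the ray $b+\bbR_{\ge0}m$.

Suppose it stays in $\fu$, so $m\in\fu$. If $m\in B(\bbZ)$, the term is $z^p$ for $m=p$ and zero otherwise, by Definition-Lemma \ref{def:theta}. If $m\notin B(\bbZ)$ it is zero. Indeed, crossing a wall that contains $m$ multiplies this coefficient by a constant, and by the proof of Definition-Lemma \ref{lem:B} there is a loop along which the product of these constants is not $1$ modulo $\fm$.

Otherwise the ray meets a wall. If this lies in an outer facet, the term is zero by Proposition \ref{prop:walls}(3). If not, let $\fu'$ be the next chamber. By (1) and (2) of the proposition, the terms in the chart $\fu$ with exponent pointing towards $\fu'$ are obtained by rewriting the terms in the chart $\fu'$ with exponent pointing into $\fu'$. We repeat with each of these. The process stops, because a ray in $\sigma$ meets finitely many walls, and each bend or crossing of a facet contributes a factor in $\fm$. It lists the broken lines ending at $b$, traced backwards.
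\end{proof}

Taking $A=k[[t]]$ we obtain Theorem \ref{thm:main}(2). We will also need to recover the monomials from the theta functions.

\begin{lemma}\label{lem:powers}
Fix $q$ and $j$. For all large $N$, $\theta_{Nq}$ is a constant multiple of $(z^q)^N$ on $Y_q$ modulo $\fm^j$.
\end{lemma}

\begin{proof}
We have $z^q=\theta_q(1+\epsilon)$ with $\epsilon\in\fm R[1/\theta_q]$. By the binomial formula, $(z^q)^N$ is the image of an element $f_N\in R/\fm^j$ divisible by $\theta_q^{N-C}$, with $C$ independent of $N$. If $q\notin\sigma$ then $\theta_q$ is nilpotent on $Y_\sigma$, so $f_N$ vanishes there. If $q\in\sigma$, the exponents of $f_N$ in any chart $\fu\subset\sigma$ lie within a bounded distance of $Nq$. For large $N$ one of them can lie in $\fu$ only if $q\in\fu$, and then $f_N$ is a constant multiple of $z_\fu^{Nq}$. So $c_p(f_N)=0$ for $p\ne Nq$, and $c_{Nq}(f_N)$ is a unit.
\end{proof}

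\section{Change of model}\label{sec:change}

\subsection{The two parameter family}

Let $R=R(\cV_0)$ be a broken toric model, with complex $B$, and let $R'=R(\cV_1)$ be any model. Form $\cR$ as in Construction \ref{const:rees}, writing $x,y$ for $x_0,x_1$. Then $t=xy$, and
\[
\cR[1/y]=R\otimes_OO[y^{\pm1}],\qquad\cR[1/x]=R'\otimes_OO[x^{\pm1}].
\]

\begin{lemma}\label{lem:mumford}
There is a piecewise linear function $\varphi$ on $B$, convex with integer slopes on each $\sigma$, with the following properties. The components of $\Spec\cR/(x,y)$ correspond to the maximal domains of linearity $\tau\subset\sigma$. If $\varphi_\tau$ is the linear extension of $\varphi|_\tau$, then $\cR/x\subset R_0[y^{\pm1}]$ is the subring on which all the valuations
\[
\nu_\tau(y^az^m)=a-\varphi_\tau(m)
\]
are non-negative. The ring $\cR/(x,y)$ is broken toric, with monomial basis $y^{\varphi(q)}\os_q$, $q\in B(\bbZ)$.
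\end{lemma}

\begin{proof}
By Proposition \ref{prop:rees}, $\cR/x$ is $S_2$ and flat over $k[y]$. It is smooth over $k[y]$ at the generic points of $y=0$, and $\Omega$ generates the relative canonical sheaf there. So $\cR/x$ is cut out of $R_0[y^{\pm1}]$ by the valuations of these points. Each has value $1$ on $y$, and log discrepancy zero for the invariant form on $\Spec k[\Lambda_\sigma][y^{\pm1}]$. It is therefore toric, of the form $\nu_\tau$ for an integral linear function $\varphi_\tau$.

The normalization of the component $\sigma$ is thus spanned by the $y^az^q$ with $q\in\sigma$ and $a\ge\varphi_\sigma(q):=\max_\tau\varphi_\tau(q)$. The ring $\cR/x$ is spanned by the $y^a\os_q$ with $a\ge\varphi(q):=\max_{\sigma\ni q}\varphi_\sigma(q)$. Since the normalization is finite, $\varphi=\varphi_\sigma$ on $\sigma$. The lemma follows.
\end{proof}

Let $A=k[[x,y]]$ and $A'=k((y))[[x]]$. Lift $y^{\varphi(q)}\os_q$ to a homogeneous $s_q\in\cR$, and put $\cR_q=(\cR\otimes A)[1/s_q]$. By flatness $\cR_q/x^j$ embeds in its localization at $y$. That localization is the ring $\cO(Y_q)/x^j$ for the family $\cR\otimes A'=R\otimes_OA'$. We call elements of the subring \emph{integral}. The following is the key point.

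\begin{proposition}\label{prop:integral}
The monomial system of $R\otimes_OA'$ can be scaled so that, modulo each $x^j$, the $z^q$ and the constants of Definition \ref{def:system} are integral units.
\end{proposition}

\begin{proof}
We run the existence proof of Theorem \ref{thm:monomials} over $A'$, starting from the $y^{\varphi(q)}\os_q$, with chambers refining the cones $\tau$. In Step 1 we choose integral lifts of the $z^v$ and of the constants. Then the lifts of the $z^q$ are integral units.

Consider Step 2 for $\fu\subset\tau$. For $q$ interior to $\tau$, Lemma \ref{lem:mumford} shows that $\cR_q/x$ is the Laurent polynomial ring over $k[[y]]$ in the $y^{\varphi_\tau(e)}z^e$. So $\cR_q/x^{j+1}$ is the Laurent polynomial ring over $A/x^{j+1}$ in the $z_\fu^e$, and $\Omega/\Omega_\fu$ is a unit of this ring. Identifying $J=x^jk((y))$ with $k((y))$, we obtain
\[
\ord_y g_{\fu,m}\ge\varphi_\tau(m)\qquad\text{for }\fu\subset\tau .
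\]

Now let $q\in\tau$ be general. As $\varphi$ is convex on $\sigma$, its slope does not decrease along the ray $q+\bbR_{\ge0}m$. That is, $\varphi_{\tau'}(m)\ge\varphi_\tau(m)$ for every $\tau'$ that the ray passes through. So \eqref{eq:transport} gives
\[
\ord_yh_m(q)\ge\varphi_\tau(m).
\]
By piecewise linearity this holds for all $q\in\tau$. Thus $\nu_\tau(h(q))\ge0$ for every $\tau\ni q$, and $h(q)\in\cR_q/x$ by Lemma \ref{lem:mumford}. So the correction in Step 3 is integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3) and (4)]
Reducing Proposition \ref{prop:integral} modulo the powers of $(x,y)$ gives a monomial system for $\cR\otimes A$. Its functionals $c_q$ are the restrictions of those of $R\otimes_OA'$, as both extract the same coefficient in the same chart. So the theta functions $\vartheta_q$ of $\cR\otimes A$ are proportional to the theta functions $\theta_q$ of $R$, over the fraction field of $A'$, and hence over that of $A$.

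If $R'$ is broken toric, the same holds for $R'$, by exchanging $x$ and $y$. The $\vartheta_q$ are unique up to constants, so the two models have proportional theta functions. This proves (3).

For (4), take $\cV_1=\{v\}$ with $v$ integral, and scale each $\theta_q$ so that $v(\theta_q)=0$. The $\vartheta_q$ are a basis of
\[
\cR\otimes k((x))[[y]]=R'\otimes_Ok((x))[[y]],
\]
and $\theta_q$ is a primitive vector proportional to $\vartheta_q$. So the $\theta_q$ are a basis of $R'\otimes k[[t]]$, which is the statement for $v$. Every rational point of $\Sk$ becomes integral after base change, and these points are dense. The general case follows by continuity.
\end{proof}

\subsection{Change of compactification}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
After base change we again have $K=k(t)$. The automorphisms $t\mapsto\lambda t$, $\lambda\in k^\times$, take broken toric models to broken toric models. By Theorem \ref{thm:main}(3) they permute the finitely many lines $\hK\theta_q$ of each degree. As $k^\times$ is divisible, they fix each line. So the lines are defined over $k$.

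Now let $U$ be affine. For a compactification $(X,D,L)$ as in Example \ref{ex:constant}, write $R(L)\subset\cO(U)[T]$ for the section ring over $k$. The form $\Omega_X$ spans the space of top log forms on the smooth locus of $U$, so it and $\Sk$ depend only on $U$. A Veronese subring of a broken toric model is a broken toric model, and the monomial system restricts to it. So the theta functions of degree one for $dL$ are those of degree $d$ for $L$.

For any two compactifications we have $R(L_1)\subset R(dL_2)$ for large $d$. It is therefore enough to prove the following: if $R(L_1)\subset R(L_2)$ and $L_2$ has a broken toric model $R^2$, then $L_1$ has one, and its theta functions are a subset of those of $L_2$.

The subring $R(L_1)$ is defined by bounds on the valuations of the boundary divisors of $X_1$. The Gauss extensions of these valuations to $K(U)$ lie in $\Sk$. By Theorem \ref{thm:main}(4), $R(L_1)$ is spanned by a subset of the theta functions $\theta_q$ of $L_2$. Let $R^1=R^2\cap(R(L_1)\otimes K)$. This is the model for $L_1$ defined by the valuations of $R^2$, and suitable multiples of these $\theta_q$ are an $O$-basis. So each component of its central fibre is the spectrum of a monomial subalgebra of some $k[\Gamma_\sigma]$. The two have the same fraction field, namely the residue field of the valuation. Thus $R^1$ is broken toric, with monomial basis given by these $\theta_q$, and its open sets $Y_\sigma$ are among those of $R^2$.

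Let $\theta_q\in R^1$. Then $\theta_{Nq}\in R^1$ for all $N$, as its reduction is a multiple of $\os_q^{\,N}$. By Lemma \ref{lem:powers}, modulo $t^j$ the function $z^q$ is a constant multiple of $\theta_{(N+1)q}/\theta_{Nq}$. So it lies in the subring
\[
R^1[1/\theta_q]/t^j\subset R^2[1/\theta_q]/t^j .
\]
Hence the monomial system of $R^2$ restricts to one for $R^1$. The functionals $c_q$ restrict as well, and the claim follows. The last sentence of the theorem follows from Theorem \ref{thm:main}(1).
\end{proof}

\section{Mirror families}\label{sec:mirror}

We recall what we need from \cite[\S\S2--4]{GHS}. Let $B$ be a conical polyhedral affine manifold without boundary, in the sense of that paper. A consistent conical wall structure on $B$ over $k[t]/t^j$ determines a flat algebra with basis $\vartheta_q$, $q\in B(\bbZ)$. Modulo $t$ this is the Stanley-Reisner ring of $B$, which is demi-normal, with its monomial basis. Outside codimension two its spectrum is glued from charts as in Proposition \ref{prop:walls}(1),(2). In each chart $\vartheta_p$ is the sum over broken lines. The homogeneous coordinate ring of a projective family is obtained by applying this to the cone over a compact manifold.

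\begin{lemma}\label{lem:GHS}
For each $q\in B(\bbZ)$ there is a unit $z^q$ on $\{\vartheta_q\ne0\}$ that equals $z_\fu^q$ for every chamber $\fu\ni q$. These satisfy Definition \ref{def:system}\textup{(1)}. For $q\in\fu$, the coefficient of $z_\fu^q$ in $\vartheta_p$ is $\delta_{pq}$. The forms $\Omega_\fu$ agree up to sign on overlaps, and generate the relative canonical sheaf outside codimension two.
\end{lemma}

\begin{proof}
Crossing a wall that contains $q$ fixes $z^q$, and for such a wall in a facet $\rho$ it is a unit on $Y_\rho$. So $z^q$ is defined on $\{\vartheta_q\ne0\}$ outside codimension two. It extends, because the family is flat with $S_2$ central fibre. Multiplicativity can be checked in the charts.

Consider a broken line ending at a general $b\in\fu$ with final exponent $q\in\fu$. The ray $b+\bbR_{\ge0}q$ stays in the interior of $\fu$, so the line never crosses a wall. This gives the coefficient. The last statement follows from the gluing formulas, since $f_\fd\in E_\fd$.
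\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
(1) Let $R$ be the homogeneous coordinate ring. The squares of the $\Omega_\fu$ glue to a degree zero generator of $\omega^{[2]}_{R/k[[t]]}$. After a base change of degree two we can scale $\Omega_X$ so that $\Omega^2$ is this generator. The central fibre is slc, so by inversion of adjunction this is the scaling of Assumption \ref{ass:setup}. By Remark \ref{rem:recognition}, $R$ is a broken toric model. By Lemma \ref{lem:GHS} the $z^q$ are a monomial system with $c_q(\vartheta_p)=\delta_{pq}$. Now apply the uniqueness in Theorem \ref{thm:monomials}.

(2) We use the following from \cite{KWY}.
\begin{itemize}
\item The mirror algebra is finitely generated. Its fibres over the structure torus are normal. Its central fibre is the Stanley-Reisner ring of the essential dual fan $B$ of $(Y,D_Y)$, which is slc and Gorenstein with trivial canonical class.
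\item To any finite order at the central fibre, the algebra and its basis are obtained as above from the canonical scattering diagram.
\item A divisor $W$ supported on $D_Y$ grades the algebra and the charts, with $\deg z^\gamma=W\cdot\gamma$ for a curve class $\gamma$, and $\deg\vartheta_q=W^{\mathrm{trop}}(q)$.
\end{itemize}

Take $W$ ample and effective with support $D_Y$. If $V$ lies over the character $\chi$, substitute $z^\gamma=\chi(\gamma)\tau^{W\cdot\gamma}$. We obtain a positively graded ring $\cA$, flat over $k[\tau]$, with $\deg\tau=1$. Its fibre at $\tau=1$ is $\cO(V)$, and its fibre at $\tau=0$ is the Stanley-Reisner ring. So $\cA$ is normal, and its relative canonical module has a generator $\Omega'$ of degree zero. After scaling, $\Omega'=\pm\Omega_\fu$ in every chart, since the ratio of the squares is a function of degree zero. By inversion of adjunction $(\Spec\cA,(\tau=0))$ is lc. Thus $\Proj\cA$ is a compactification of $V$ as in Assumption \ref{ass:setup}, with $L$ the $\bbQ$-divisor of $\tau$, section ring $\cA$, and $\Omega=\Omega'\wedge\dlog\tau$.

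Let $R=\cA\otimes_{k[\tau]}O[w]$, where $\tau=tw$ and $\deg w=1$. Its generic fibre is $\cA\otimes K$, and its central fibre is the polynomial ring in $w$ over the Stanley-Reisner ring. Since $\Omega=\Omega'\wedge\dlog w$, this is a broken toric model. By Lemma \ref{lem:GHS} the functions $z^qw^i$ are a monomial system, and the corresponding theta functions are the $\vartheta_qw^i$. As functions on $V$ these are scalar multiples of the $\vartheta_q$. This proves (2).

The final statement follows from Theorems \ref{thm:main}(3) and \ref{thm:affine}.
\end{proof}

\end{document}
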